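# The Weyl problem for unbounded convex sets in hyperbolic 3-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schlenker asked whether every complete conformal metric of curvature at least −1 on an open subset of the Riemann sphere is the boundary datum of a unique convex subset of $\mathbb H^3$. We prove that such a set always exists. Uniqueness fails as literally stated, but always holds under a natural Sobolev condition. In particular, a quasicircle is determined by the gluing map of its convex hull. We also show that a compact hyperbolic 3-manifold with arbitrary convex boundary is determined by its boundary metric.

## 1. Introduction

### The problem

Let $\mathbb H^3$ be the unit ball $B$ with metric $\lambda^{-2}|dp|^2$, where $\lambda(p)=(1-|p|^2)/2$. Put $S=\partial B$ and $G=\mathrm{PSL}_2(\mathbb C)$.

A *convex set* is a closed convex subset $C\subsetneq\mathbb H^3$ of dimension 2 or 3. Its ideal boundary is $\Lambda=\overline C\cap S$. If $\dim C=3$, its *full boundary* $\hat\Sigma$ is the boundary of $\overline C$ in $\mathbb R^3$. If $\dim C=2$, then, following Alexandrov, $\hat\Sigma$ is the double of the disc $\overline C$ along its boundary circle. In both cases $\hat\Sigma$ is a topological sphere, oriented as in §2. Each component of $\Sigma=\hat\Sigma\setminus\Lambda$ carries the induced path metric. Maps to $\hat\Sigma$ are also regarded as maps to $\mathbb R^3$.

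A *boundary datum* is a nonempty open set $U\subset\hat{\mathbb C}$ with a conformal metric $h=e^{2u}|dz|^2$ that makes each component a complete Alexandrov surface of curvature $\ge-1$. No smoothness is assumed. Put $E=\hat{\mathbb C}\setminus U$.

A *realization* of $(U,h)$ is a convex set $C$ with an orientation-preserving homeomorphism $\varphi:\hat{\mathbb C}\to\hat\Sigma$ that maps $(U,h)$ isometrically onto $\Sigma$. We call it

- *holomorphic* if $\varphi$ is holomorphic on the interior of $E$;
- *conformal* if $\varphi\in W^{1,2}(\hat{\mathbb C},\mathbb R^3)$ and $D\varphi$ is conformal (possibly zero) almost everywhere on $E$.

Conformal realizations are holomorphic, because 1-quasiconformal maps are. Schlenker's question ([S2], [S3, Question 1.5]) is whether every boundary datum has a holomorphic realization, and whether the convex set is unique.

### Previous results

For $U=\hat{\mathbb C}$, existence is due to Alexandrov [A] and uniqueness to Pogorelov [P].

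For compact hyperbolic manifolds with smooth strictly convex boundary, Labourie [L] proved existence and Schlenker [S1] uniqueness. Slutskiy [Sl] proved existence for all Alexandrov metrics in the quasi-Fuchsian case. Prosanov proved existence and generic uniqueness for cone metrics [Pr1], and uniqueness in the Fuchsian case [Pr2]. Dular and Schlenker [DS] recently proved uniqueness for convex cores of convex cocompact manifolds, a conjecture of Thurston.

Without a group action, Bonsante, Danciger, Maloni and Schlenker [BDMS] proved existence when $E$ is a quasicircle and $h$ has constant curvature in $[-1,0)$. Mesbah [Me] treated variable curvature. Schlenker [S3] proved existence when $U$ is a disjoint union of uniform quasidiscs and $h$ is smooth, with curvature in $[-1+\epsilon,-\epsilon]$ and bounded derivatives. Uniqueness was left open in these settings.

A related problem does not prescribe $E$, but asks that the components of $\Lambda$ be round discs or points. It is solved for surfaces with countably many ends [LW, Z1, Z2]. Rigidity is also known when $\Lambda$ has zero length [LLR].

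### New results

**Theorem 1.**

(a) Every boundary datum has a conformal realization $(C,\varphi)$, unique up to the action of $G$.

(b) Suppose $\partial U$ has zero area and is removable for continuous $W^{1,2}$ functions. Then every holomorphic realization is conformal, and so is unique up to $G$.

(c) There is a boundary datum of curvature $-1$ with two holomorphic realizations whose convex sets are not congruent.

Uniqueness comes from the following theorem, in which $\mathcal H^2$ denotes Hausdorff measure.

**Theorem 2.** Let $C_1,C_2$ be convex sets and $\varphi_i:\hat{\mathbb C}\to\hat\Sigma_i$ orientation-preserving homeomorphisms. Suppose that $\varphi_1^{-1}(\Sigma_1)=\varphi_2^{-1}(\Sigma_2)=U$, and that both maps induce the same path metric on $U$. Suppose there is a set $N\subset E=\hat{\mathbb C}\setminus U$ such that

1. $(\varphi_1,\varphi_2)(N)\subset\mathbb R^6$ is $\mathcal H^2$-null;
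2. at each point of $E\setminus N$, both maps are differentiable, with conformal (possibly zero) differential.

Then there is $\gamma\in G$ with $C_1=\gamma C_2$ and $\varphi_1=\gamma\varphi_2$ on $\overline U$.

For $K\in[-1,0)$, an oriented quasicircle bounds two complete discs of curvature $K$ that enclose a convex set. For $K=-1$ this set is its convex hull. Isometric parametrizations of the two discs extend to the circle and differ there by a quasisymmetric *gluing map*. Every quasisymmetric map occurs [BDMS].

**Corollary 3.** For every $K\in[-1,0)$, the gluing map determines the quasicircle up to $G$.

Let $M$ be a compact orientable 3-manifold with nonempty boundary whose interior has a convex cocompact hyperbolic metric. A *convex structure* on $M$ is a homeomorphism to a quotient $C/\Gamma$, where $C$ is a 3-dimensional convex set and $\Gamma<G$ is discrete and torsion-free.

**Corollary 4.**

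(a) Two convex structures on $M$ that induce the same metric on $\partial M$ differ by an isometry homotopic to the identity relative to $\partial M$.

(b) For every Alexandrov metric $d$ of curvature $\ge-1$ on $\partial M$, there is a convex set $C$ with a discrete faithful action of $\pi_1M$ such that $\Sigma/\pi_1M=(\partial M,d)$. If $\dim C=3$, this identification extends to a convex structure on $M$.

Corollary 3 is the universal form of Thurston's conjecture. Corollary 4 contains the global rigidity theorems of [S1] and [DS]. It also confirms the two conjectures made in [Sl], allowing for the degenerate case, which occurs already for Fuchsian convex cores.

### Method

Existence follows Slutskiy's scheme [Sl]: approximate the metric by smooth ones, realize these, and exclude degeneration by an estimate that uses convexity but no regularity. His estimate rests on the Margulis lemma, which needs a group. We replace it by an area bound and a capacity argument, as in the uniformization of metric surfaces [LyW]. Truncating the conformal factor is an idea of [S3].

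Uniqueness rests on a new Lefschetz count for nearest-point projections, and does not use Pogorelov's rigidity theorem. The strategy of forcing three fixed points where only two can exist is borrowed from He and Schramm [HS].

## 2. The nearest-point projection

We recall standard facts about the nearest-point projection $\pi:\mathbb H^3\to C$; see [EM]. Its local Lipschitz constant at $p$ is at most $1/\cosh d(p,C)$. It extends continuously to $\overline B$, fixing $\Lambda$ and sending $S\setminus\Lambda$ into $\mathbb H^3$. It lifts to a continuous map
$$r:\overline B\setminus C\to\hat\Sigma;$$
in dimension 2 one chooses the sheet facing the point.

For $p\notin\overline C$, the map $r$ is constant on the ray from $\pi(p)$ through $p$, including its ideal endpoint. We call this a *normal ray* at $r(p)$. Every $y\in\Sigma$ has one. It makes an angle of at least $\pi/2$ with every segment from $y$ to a point of $C$.

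The fibres of $r|_S$ are points, arcs or closed discs. So $r|_S$ is monotone (preimages of connected sets are connected) and has degree $\pm1$. We orient $\hat\Sigma$ so that the degree is 1.

**Lemma 5.** In the Euclidean metric:

(i) $\pi$ is 2-Lipschitz on $\overline B$;

(ii) the image of $\hat\Sigma$ meets each ball of radius $\rho$ in area at most $16\pi\rho^2$;

(iii) $|\xi-r(\xi)|\le c\,\lambda(r(\xi))$ for $\xi\in S$, where $c$ depends only on $C$.

Estimates like (i) and (ii) appear in [LW].

*Proof.* (i) The function $\log\lambda$ is 1-Lipschitz in the hyperbolic metric. At distance $t$ from $C$, the Euclidean local Lipschitz constant of $\pi$ is therefore at most $e^t/\cosh t\le2$.

(ii) Let $Q$ be the intersection of the closed ball with $\overline B$. Every normal ray starting in $Q$ meets $\partial Q$, so the set in question lies in $\pi(\partial Q)$. Since $Q$ is convex, $\partial Q$ has area at most $4\pi\rho^2$.

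(iii) After a Möbius transformation we may assume $0\in C$. A normal ray at $y\ne0$ then lies beyond the hyperbolic plane through $y$ orthogonal to the radius. That half-space has Euclidean diameter at most $2\lambda(y)/|y|$. ∎

## 3. Proof of Theorem 2

Let $r_i$ be the map $r$ for $C_i$, and let $d_U$ be the common path metric on $U$. Given $\gamma\in G$, call $x\in U$

- a *1-contact* if $\gamma\varphi_2(x)\notin C_1$ and $r_1(\gamma\varphi_2(x))=\varphi_1(x)$;
- a *2-contact* if $\gamma^{-1}\varphi_1(x)\notin C_2$ and $r_2(\gamma^{-1}\varphi_1(x))=\varphi_2(x)$.

Thus, at a contact, one of the two corresponding points lies on a normal ray issuing from the other.

**Lemma 6.** A 1-contact $x$ is an isolated fixed point of index 1 of $T=\varphi_1^{-1}r_1\gamma\varphi_2$. Hence every $\gamma'$ close to $\gamma$ has a 1-contact close to $x$. The symmetric statements hold for 2-contacts.

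*Proof.* Put $p=\gamma\varphi_2(x)$. Near $p$, the map $r_1$ shrinks lengths by a factor $\kappa<1$. For $z$ near $x$ and $q$ on the segment $[p,\gamma\varphi_2(z)]$,
$$d_U(\varphi_1^{-1}r_1(q),x)\le\kappa\, d(q,p)\le\kappa\, d_U(z,x).$$
Sliding $q$ to $p$ deforms $T$ to the constant map $x$, with no other fixed point near $x$ during the deformation. So the index is 1. Fixed points of nonzero index persist under perturbation. ∎

**Lemma 7.** No $\gamma\in G$ has contacts at three distinct points.

*Proof.* By Lemma 6, it suffices to prove this for a dense set of $\gamma$. Absorbing a given $\gamma$ into $\varphi_2$, we look for suitable elements close to the identity.

*Step 1: general position.* Use the upper half-space model with $\infty\notin\Lambda_1$, and write $\varphi_i=(w_i,t_i)$. Consider
$$\gamma(w,t)=(e^sw+b,\ e^st),\qquad (s,b)\in\mathbb R\times\mathbb C.$$
If $\varphi_1(x)=\gamma\varphi_2(x)$ with $x\in U$, then $(s,b)$ is the value at $x$ of a fixed locally Lipschitz map on $(U,d_U)$. Since $U$ has $\sigma$-finite area, these parameters form a null set in $\mathbb R^3$. Fix a small $s$ for which the corresponding set of $b$ is null.

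For $x\in E$, the equation reads $F(x)=b$, where $F=w_1-e^sw_2$. The set $F(N)$ is null by hypothesis. By Sard's lemma for points of differentiability, so is the image of the subset of $E\setminus N$ where $DF$ is singular. Choose a small $b$ outside these three null sets. Replace $(C_2,\varphi_2)$ by its image under $\gamma$; we now count contacts of the identity.

Let $Z$ be the set where $\varphi_1=\varphi_2$ as maps to $\overline B$. Then $Z\subset E\setminus N$, and $D(w_1-w_2)$ is invertible at each point of $Z$. So $Z$ is compact and discrete. Let $m$ be its cardinality.

*Step 2: the structure near $Z$.* Put $P_i=\varphi_i^{-1}r_i:S\to\hat{\mathbb C}$, a map of degree 1. Given $x\in Z$, centre a holomorphic coordinate $z$ at $x$, and translate so that $\varphi_i(x)=0$. Since $t_i\ge0$,
$$\varphi_i(z)=(L_iz,0)+o(|z|)$$
with $L_i$ real linear. By Lemma 5(iii), as $z\to0$,
$$P_i(\xi)=z\quad\Longrightarrow\quad \xi=L_iz+o(|z|).\tag{1}$$
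Since $P_i^{-1}(0)=\{0\}$, the local degree of $P_i$ at 0 is 1. If $L_i\ne0$, then $L_i$ is invertible, and (1) gives $DP_i(0)=L_i^{-1}$. Hence $\det L_i>0$. In all cases, therefore, $L_iz=a_iz$ with $a_i\in\mathbb C$, and $a_1\ne a_2$.

*Step 3: two maps to $S$.* For $z\notin Z$, take the complete geodesic through $\varphi_1(z)$ and $\varphi_2(z)$. Name its ends so that
$$\eta_2(z),\ \varphi_1(z),\ \varphi_2(z),\ \eta_1(z)$$
occur in this order. On all of $E$, including $Z$, we take $\eta_1=\varphi_2$ and $\eta_2=\varphi_1$.

Near a point of $Z$, rescaling by $1/|z|$ shows that
$$\eta_1(z)=a_2z+o(|z|),\qquad \eta_2(z)=a_1z+o(|z|).$$
So $\eta_1,\eta_2:\hat{\mathbb C}\to S$ are continuous. They coincide exactly on $Z$, each time with index 1. The Lefschetz coincidence formula gives
$$\deg\eta_1+\deg\eta_2=m.\tag{2}$$

*Step 4: fixed points.* Put $A_i=P_i\eta_i:\hat{\mathbb C}\to\hat{\mathbb C}$. We claim that the fixed points of $A_i$ are the $i$-contacts and the points of $Z$, and that each has index 1. By symmetry, take $i=1$.

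A point $x\in U$ is fixed exactly when the ray from $\varphi_1(x)$ through $\varphi_2(x)$ is a normal ray at $\varphi_1(x)$. This means that $x$ is a 1-contact. For $z$ near such an $x$, slide $\eta_1(z)$ back along the geodesic to $\varphi_2(z)$. By convexity the moving point stays outside $C_1$. This deforms $A_1$ to $T$ without changing the fixed points, so the index is 1 by Lemma 6.

A point $x\in E$ is fixed exactly when $\varphi_2(x)=\varphi_1(x)$, that is, when $x\in Z$. Use the coordinates of Step 2. Fix a small $\delta>0$, and consider the circle $|z|=\epsilon\ll\delta$. Deform $\eta_1(z)$ linearly to $a_2z$, and then through the loops
$$\xi_\tau(z)=a_1z+\tau(a_2-a_1)z,\qquad 1\le\tau\le\delta/\epsilon.$$
By (1), the moving point is never in $P_1^{-1}(z)$. The last loop winds once around 0, at a distance bounded below independently of $\epsilon$. So $|P_1\xi_{\delta/\epsilon}(z)|>|z|$ for small $\epsilon$. The index is therefore the winding number of $P_1\xi_{\delta/\epsilon}$. This is the local degree of $P_1$, namely 1.

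Let $n$ be the number of 1-contacts plus the number of 2-contacts. The Lefschetz fixed point formula and (2) give
$$n+2m=(1+\deg\eta_1)+(1+\deg\eta_2)=2+m.$$
Hence $n\le2$. ∎

*Proof of Theorem 2.* Take $x_1,x_2,x_3\in U$ whose $\varphi_1$-images in $\mathbb H^3$ are distinct. Choose unit-speed normal rays $\nu_{ij}$ of $C_i$ at $\varphi_i(x_j)$. For fixed $i$ their ideal endpoints are distinct, since they have distinct images under $r_i$. So for $j\ne k$,
$$d(\nu_{ij}(a),\nu_{ik}(b))=a+b+O(1)$$
uniformly in $a,b\ge0$.

For $s\in\mathbb R^3$ put $p_j=\nu_{1j}(s_j^+)$ and $q_j=\nu_{2j}(s_j^-)$, where $s_j^\pm=\max(\pm s_j,0)$. Then
$$d(p_j,p_k)-d(q_j,q_k)=s_j+s_k+O(1).$$
The linear map $s\mapsto(s_j+s_k)_{j<k}$ is invertible. By Brouwer's theorem, the three left-hand sides vanish simultaneously for some $s$. The two triangles are then congruent, so some $\gamma\in G$ satisfies $\gamma q_j=p_j$ for all $j$. If $s_j>0$, then $x_j$ is a 1-contact of $\gamma$. If $s_j<0$, it is a 2-contact.

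We claim that $s=0$. Otherwise we contradict Lemma 7, as follows.

- If no $s_j$ vanishes, $\gamma$ has three contacts.
- If only $s_3$ vanishes, perturb $\gamma$ so that it sends $q_3$ to $\nu_{13}(a)$ for a small $a>0$. This creates a contact at $x_3$. The other two persist by Lemma 6.
- Suppose $s_1\neq0$ and $s_2=s_3=0$. The continuous functions $d(\nu_{12}(a),p_3)$ and $d(q_2,\nu_{23}(b))$ have the same positive value at $a=0$ and $b=0$. By the angle property of normal rays, they are strictly larger for $a,b>0$. So they agree for some arbitrarily small $a,b>0$. There is then $\gamma'$ close to $\gamma$ with $\gamma'q_2=\nu_{12}(a)$ and $\gamma'\nu_{23}(b)=p_3$. It has contacts at $x_2$, at $x_3$, and near $x_1$.

Thus $s=0$. By continuity, $d(\varphi_1(x),\varphi_1(y))=d(\varphi_2(x),\varphi_2(y))$ for all $x,y\in U$. So some isometry $\gamma$ of $\mathbb H^3$ satisfies $\varphi_1=\gamma\varphi_2$ as maps $U\to\mathbb H^3$.

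In particular, $C_1$ and $\gamma C_2$ have the same boundary in $\mathbb H^3$. If this boundary is not planar, the two sets share an interior point and hence are equal. If it is planar, both sets are half-spaces or both are 2-dimensional, according to whether $\varphi_1:U\to\mathbb H^3$ is injective. In the planar case, compose $\gamma$ with the reflection in that plane if necessary.

We now have $C_1=\gamma C_2$ and $\varphi_1=\gamma\varphi_2$ as maps $\overline U\to\hat\Sigma_1$. Both $\varphi_i$ preserve orientation, so $\gamma\in G$. ∎

## 4. Metrics of curvature at least −1

We use three published results.

**(F1)** [Re, Ri, BGP]. Alexandrov surfaces have isothermal coordinates. For a boundary datum, $u$ is locally a difference of subharmonic functions, and $e^{2u}\in L^1_{\rm loc}$ is the area density. Moreover $\Delta u\le e^{2u}$, and the atoms of $-\Delta u$ have mass less than $2\pi$. A ball of radius $R$ has area at most $2\pi\cosh R$.

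**(F2)** Suppose $h_n=e^{2u_n}|dz|^2$ are smooth metrics of curvature $\ge-1$, with $u_n\to u$ and $e^{2u_n}\to e^{2u}$ in $L^1_{\rm loc}(U)$. Then each point of $U$ has a neighbourhood on which $d_{h_n}\to d_h$ uniformly. This is Reshetnyak's convergence theorem [Re, §7.3], applied to the weakly convergent positive measures $e^{2u_n}-\Delta u_n$ and $e^{2u_n}$.

**(F3)** [A, P]. A smooth metric of curvature $>-1$ on the sphere is induced on the smooth boundary of a compact strictly convex body in $\mathbb H^3$.

By Kato's inequality, $\Delta\min(u,0)\le1$, so $u$ is locally bounded below. Let $g$ be the round metric of curvature 1 on $\hat{\mathbb C}$. Choose the coordinate so that $\infty\in U$, and write $D(x,\rho)$ for Euclidean discs.

**Lemma 8.**

(i) $h/g\to\infty$ at $\partial U$.

(ii) There is an absolute constant $c_0>0$ with the following property. If $x,y\in E$ and $0<\rho=|x-y|\le\frac18\operatorname{diam}E$, then $e^u\ge c_0/\rho$ on $U\cap D(x,2\rho)$.

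*Proof.* We first prove a nonsmooth form of Yau's Schwarz lemma [Y]. Let $h_0=e^{2u_0}|dz|^2$ be smooth, of curvature $\le-1$, on an open set $V\subset U$. Suppose $h_0\le h$ near $U\cap\partial V$. We claim that $h_0\le h$ on $V$.

Extend $v=(u_0-u)^+$ by zero to $U$. It is locally bounded, and Kato's inequality gives
$$\Delta v\ge e^{2u}(e^{2v}-1)\ge2e^{2u}(v+v^2).$$
In particular $v\in W^{1,2}_{\rm loc}$. In a component of $U$, let $\delta$ be the $h$-distance from a base point. Put $\zeta=\min(1,(R+1-\delta)^+)$ and $\chi=e^{-\delta}\zeta^3$. Testing against $\chi^2v$ gives
$$2\int\chi^2(v^2+v^3)\le\int v^2|\nabla\chi|^2\le2\int\chi^2v^2+18\int_{R\le\delta\le R+1}e^{-2\delta}\zeta^4v^2,$$
with gradients and areas taken in $h$. By Hölder's inequality,
$$\int\chi^2v^3\le9^3\int_{R\le\delta\le R+1}e^{-2\delta}.$$
By (F1), the right side tends to 0 as $R\to\infty$. So $v=0$, proving the claim.

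For (ii), choose $e\in E$ with $|e-x|\ge4\rho$. Apply the claim with $V=U$ and the hyperbolic metric of $\hat{\mathbb C}\setminus\{x,y,e\}$. Normalize $x=0$ and $y=1$. Then $e$ ranges over the compact set $\{4\le|e|\le\infty\}$, so the density is uniformly bounded below on $D(0,2)$.

For (i), let $x\in\partial U$. If $E$ has at least three points, compare with a thrice-punctured sphere having a puncture at $x$. Otherwise let $V$ be a punctured disc about $x$, and let $h_0$ be a small multiple of the hyperbolic metric of a larger punctured disc. ∎

## 5. Uniqueness in Theorem 1(a)

**Lemma 9.** Let $(C,\varphi)$ be a realization with $\varphi\in W^{1,2}$. There are $c,\rho_0>0$ such that, whenever $x,y\in E$ and $0<\rho=|x-y|<\rho_0$,
$$\big(\operatorname{diam}\varphi(D(x,\rho))\big)^2\le c\int_{D(x,2\rho)}|D\varphi|^2.$$

*Proof.* There is a circle $\alpha$ about $x$, of radius between $\rho$ and $2\rho$, whose image has Euclidean length $\ell$ with $\ell^2\le c\int_{D(x,2\rho)}|D\varphi|^2$. Thus $\ell$ is small when $\rho_0$ is small.

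If $\alpha$ meets $E$, then $\varphi(\alpha)$ meets $S$. Otherwise Lemma 8(ii) shows that $\alpha$ has $h$-length at least $2\pi c_0$, so $\min_\alpha\lambda(\varphi)\le\ell/(2\pi c_0)$. In both cases $\varphi(\alpha)$ lies in the closure $H$ of a hyperbolic half-space of Euclidean diameter $O(\ell)$.

The part of $\hat\Sigma$ outside $H$ is connected, as one sees from convexity in the Klein model. Hence $\varphi$ maps one side of $\alpha$ into $H$. The image of the exterior has diameter bounded below, so it is the interior that maps into $H$. ∎

Let $(C_i,\varphi_i)$ be two conformal realizations of $(U,h)$, and put $\Phi=(\varphi_1,\varphi_2)$. Suppose $x\in E$ is a density point of $E$ and a Lebesgue point of $|D\Phi|^2$. For every small $\rho$ there is $y\in E$ with $\rho\le|x-y|\le2\rho$. Lemma 9 then gives $\operatorname{diam}\Phi(D(x,\rho))=O(\rho)$. By Stepanov's theorem, $\Phi$ is differentiable almost everywhere on $E$. So condition 2 of Theorem 2 holds outside a null set $N\subset E$.

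For any $x\in E$ and small $\rho$, apply Lemma 9 to a point of $E\cap\overline D(x,\rho)$ farthest from $x$. This gives
$$\big(\operatorname{diam}\Phi(E\cap\overline D(x,\rho))\big)^2\le c\int_{D(x,2\rho)}|D\Phi|^2.$$
Let $O\supset N$ be open. Take a Whitney cover of $O$ by small discs $D_j$ such that the discs $5D_j$ lie in $O$ and have bounded overlap. Then
$$\sum_j\big(\operatorname{diam}\Phi(N\cap D_j)\big)^2\le c'\int_O|D\Phi|^2.$$
The right side can be made arbitrarily small, so $\mathcal H^2(\Phi(N))=0$.

Theorem 2 now gives $\gamma\in G$ with $C_1=\gamma C_2$ and $\varphi_1=\gamma\varphi_2$ on $\overline U$. Use a coordinate on $S$ with $\infty\notin\Lambda_1$. Then $\varphi_1-\gamma\varphi_2$ is continuous on $E$, holomorphic in its interior, and zero on its boundary. It vanishes by the maximum principle. ∎

## 6. Existence in Theorem 1(a)

Say that smooth conformal metrics $h_n=e^{2u_n}|dz|^2$ on $\hat{\mathbb C}$, of curvature $>-1$, *approximate* $(U,h)$ if

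- $u_n\to u$ and $e^{2u_n}\to e^{2u}$ in $L^1_{\rm loc}(U)$;
- the $h_n$-area of every open disc contained in $E$ tends to infinity.

**Lemma 10.** Every boundary datum has an approximating sequence with the following additional property. If $x\in E$ is a density point of $E$ and $R>0$, then $h_n=(n^2+n)g$ on $D(x,R/n)$ for all large $n$.

*Proof.* Put $\sigma=g/h$ on $U$ and $\sigma=0$ on $E$. Let $\tau_n=\max(\sigma,n^{-2})$. By Lemma 8(i), $\tau_n$ is bounded and equals $n^{-2}$ near $E$.

For a metric $g/\tau$, curvature $\ge-1$ means $\Delta_g\log\tau\ge-2-2/\tau$. By Kato's inequality, $\tau_n$ satisfies this on all of $\hat{\mathbb C}$. In particular $\tau_n\in W^{1,2}$, and the inequality can be rewritten as
$$\Delta_g\tau+2\tau+2\ge|\nabla\tau|^2/\tau.$$
The right side is jointly convex in $(\tau,\nabla\tau)$. So the inequality is preserved by averaging over rotations of the sphere.

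Let $\tilde\tau_n$ be the average of $\tau_n$ against a smooth probability density on $SO(3)$, supported on rotations of angle less than $1/n$. Choose the support so small that $\log\tau_n$ and $1/\tau_n$ change by less than $1/n$ in $L^1$. The metrics $h_n=(1+\frac1n)g/\tilde\tau_n$ then approximate $(U,h)$.

Let $x$ be a density point, and fix $R,\epsilon>0$. For large $n$, each $z\in D(x,R/n)$ admits $e,e'\in E$ with
$$|z-e|\le\epsilon/n\le|e-e'|\le3\epsilon/n.$$
If $z\in U$, Lemma 8(ii) gives $e^{u(z)}\ge c_0n/(3\epsilon)$. Taking $\epsilon$ small, we get $\tau_n=n^{-2}$ on $D(x,R/n)$. Since $R$ is arbitrary, the same holds for $\tilde\tau_n$. ∎

**Proposition 11.** Let $h_n$ approximate $(U,h)$, and let $z_0\in U$. Let $\varphi_n:(\hat{\mathbb C},h_n)\to\partial C_n$ be orientation-preserving isometries given by (F3), normalized by $\varphi_n(z_0)=0$. Then there is a realization $(C,\varphi)$ of $(U,h)$ such that, along a subsequence, $C_n\to C$ locally in the Hausdorff sense, and $\varphi_n\to\varphi$ uniformly and weakly in $W^{1,2}$.

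*Proof.* *Step 1: the limit set.* Pass to a subsequence with $C_n\to C$. Each $C_n$ has a support plane at 0, so $C\ne\mathbb H^3$.

A small closed disc $D_0$ about $z_0$ has $h_n$-area bounded below and $h_n$-diameter bounded above. So $\varphi_n(D_0)$ lies in a fixed compact subset of $\mathbb H^3$ and has Euclidean area bounded below. If $\dim C\le1$, then for every $\epsilon>0$ and large $n$ this set is covered by $O(1/\epsilon)$ balls of radius $\epsilon$. That contradicts Lemma 5(ii), so $\dim C\ge2$.

By (F2), we may assume that $\varphi_n$ converges uniformly on $D_0$. By Lemma 5(ii), the limit is nonconstant. Choose $z_1,z_2,z_3\in D_0$ at which it takes distinct values.

The projections $\pi_n$ converge to $\pi$ pointwise on $\mathbb H^3$, hence uniformly on $\overline B$ by Lemma 5(i). Since $\partial C_n$ is smooth and compact, $r_n:S\to\partial C_n$ is a homeomorphism. Define
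$$\psi_n=r\,r_n^{-1}\varphi_n:\hat{\mathbb C}\to\hat\Sigma.$$
These maps are monotone of degree 1, and $|\psi_n-\varphi_n|\to0$ uniformly in $\mathbb R^3$.

*Step 2: equicontinuity.* The maps $\varphi_n$ are conformal embeddings in $\mathbb R^3$, so Lemma 5(ii) gives $\int|D\varphi_n|^2\le32\pi$.

Identify $\hat\Sigma$ with a round sphere. The map $\hat\Sigma\to\mathbb R^3$ is at most two-to-one. By compactness, a connected subset of $\hat\Sigma$ with small image is itself small.

Fix a small $\epsilon>0$. By the Courant–Lebesgue lemma there is a small $\delta>0$ with the following property. For large $n$, every $z$ is the centre of a circle $\alpha$, of spherical radius in $(\delta,\sqrt\delta)$, such that $\psi_n(\alpha)$ lies in an open round disc $D$ of radius $\epsilon$.

The set $\psi_n^{-1}(\hat\Sigma\setminus D)$ is connected, misses $\alpha$, and contains two of $z_1,z_2,z_3$. It therefore lies outside $\alpha$, and $\psi_n$ maps the inside of $\alpha$ into $D$. So the $\psi_n$ are equicontinuous.

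A subsequence converges uniformly to a map $\varphi:\hat{\mathbb C}\to\hat\Sigma$ of degree 1. It is monotone, being a uniform limit of monotone surjections between spheres. Also $\varphi_n\to\varphi$ uniformly, and weakly in $W^{1,2}$.

*Step 3: injectivity.* Suppose a fibre $K$ of $\varphi$ is a nondegenerate continuum, with image $y\in\mathbb R^3$. Choose a closed disc $K'$ and $b>0$ with $|\varphi-y|>b$ on $K'$. For $0<a<b/2$, put
$$f(p)=\min\left(1,\frac{\log^+(b/|p-y|)}{\log(b/a)}\right).$$
For large $n$, the function $f\circ\varphi_n$ equals 1 on $K$ and 0 on $K'$. By conformality and Lemma 5(ii), summed over dyadic shells, its Dirichlet energy is $O(1/\log(b/a))$. Letting $a\to0$ shows that the condenser $(K,K')$ has zero capacity. This is impossible for two nondegenerate continua. So $\varphi$ is a homeomorphism.

*Step 4: the metric.* If $\varphi(z)$ were ideal for some $z\in U$, a neighbourhood of bounded $h_n$-diameter would collapse to a point. Hence $\varphi(U)\subset\Sigma$. By (F2), $\varphi$ does not increase lengths of curves in $U$.

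For the reverse inequality, let $z,z'$ lie in an open neighbourhood as in (F2), and put $L=d_\Sigma(\varphi(z),\varphi(z'))$. For each $\epsilon>0$ there is a path in $\mathbb H^3\setminus C$, of length at most $L+\epsilon$, whose ends $p,p'$ have $r(p),r(p')$ within $\epsilon$ of $\varphi(z),\varphi(z')$. It is obtained as follows.

- If $\dim C=3$, dilate a shortest path slightly about an interior point in the Klein model, as in [Sl].
- If $\dim C=2$, a shortest path is a segment on one sheet, or two segments meeting on the edge. Move its ends slightly off the plane, each to its own side. Move the edge point, if any, slightly out of $C$ within the plane.

For large $n$ this path misses $C_n$. Projecting it to $\partial C_n$ gives
$$d_{h_n}\big(\varphi_n^{-1}\pi_n(p),\ \varphi_n^{-1}\pi_n(p')\big)\le L+\epsilon.$$
The ray from $\pi_n(p)$ through $p$ converges to the ray from $\pi(p)$ through $p$. So $\psi_n\varphi_n^{-1}\pi_n(p)\to r(p)$, and therefore $\varphi_n^{-1}\pi_n(p)\to\varphi^{-1}r(p)$. The same holds for $p'$. Letting $n\to\infty$ and then $\epsilon\to0$ gives $d_h(z,z')\le L$.

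Thus $\varphi|_U$ is an injective local isometry. By completeness, it maps each component of $U$ isometrically onto a component of $\Sigma$. So $\varphi^{-1}(\Sigma)\setminus U$ is an open subset of $E$. If it contained a closed disc, the $\varphi_n$-images of that disc would stay in a compact subset of $\mathbb H^3$. Their areas would be bounded by Lemma 5(ii), contrary to the definition of approximation. Hence $\varphi(U)=\Sigma$. ∎

Apply Proposition 11 to the sequence of Lemma 10. It remains to show that $D\varphi$ is conformal almost everywhere on $E$.

For $x\in E$, let $\theta_n(x)$ be the angle at $\varphi_n(x)$ between the outer normal of $C_n$ and the outward radial direction. We claim that $\theta_n(x)\to0$ at every density point $x$ of $E$.

In the coordinate $\zeta=n(z-x)$, Lemma 10 shows that $h_n$ approximates a Euclidean metric on $\mathbb C$. Choose $\gamma_n\in G$ with $\gamma_n\varphi_n(x)=0$. By Proposition 11, every subsequence of $\gamma_nC_n$ has a further subsequence converging to a realization of the Euclidean plane. A horoball is one such realization. By Theorem 2 with $N=\{\infty\}$, the limit is a horoball.

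The tangent planes of $\gamma_nC_n$ at 0 converge to the tangent plane of this horoball. The segments $[0,\gamma_n(0)]\subset\gamma_nC_n$ have lengths tending to infinity, because $\varphi(x)$ is ideal. Any limit of these segments is a ray in the horoball, and so is its inner normal ray. This proves the claim.

By Egorov's theorem and the Lipschitz approximation of Sobolev maps, $E$ is exhausted, up to a null set, by compact sets $E'$ on which $\theta_n\to0$ uniformly and $\varphi$ is Lipschitz.

Put $\beta_n=\varphi_n/|\varphi_n|$ on $\hat{\mathbb C}\setminus\{z_0\}$. This map is injective, because $C_n$ is strictly convex and $0\in\partial C_n$. Its Jacobian is at least $\frac12|D\varphi_n|^2\cos\theta_n$, and $\beta_n\to\varphi$ uniformly on $E'$. Lower semicontinuity of energy, compactness of $\varphi(E')$ and the area formula give
$$\frac12\int_{E'}|D\varphi|^2\le\liminf_n\operatorname{area}\beta_n(E')\le\operatorname{area}\varphi(E')\le\int_{E'}J\varphi.$$
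Pointwise $J\varphi\le\frac12|D\varphi|^2$, with equality only when $D\varphi$ is conformal or zero. So the realization is conformal, and Theorem 1(a) is proved. ∎

## 7. The remaining statements

**Proof of Theorem 1(b).** Let $(C,\varphi)$ be a holomorphic realization. On $U$, the function $\lambda(\varphi)e^u$ is an upper gradient of $\varphi$. Its square integrates to the Euclidean area of $\Sigma$, which is finite by Lemma 5(ii). On the interior of $E$, the map $\varphi$ is holomorphic and injective, so it has finite energy there too. Removability gives $\varphi\in W^{1,2}(\hat{\mathbb C})$. Since $\partial U$ is null, the realization is conformal. ∎

**Proof of Theorem 1(c).** On each bounded gap $(a,b)$ of the middle-thirds Cantor set, put $T(x)=\sqrt{(x-a)(b-x)}$. Put $T=0$ elsewhere on $\mathbb R$. In the upper half-space, let
$$C_0=\{(x+iy,t):t>0,\ t\ge T(x)\}.$$
This is the complement of a union of open hyperbolic half-spaces, so it is convex.

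The graph of $T$ is locally rectifiable. Parametrize it by arclength as $(x(s),t(s))$, and put
$$\varphi_0(s+iy)=(x(s)+iy,\ t(s)),\qquad\varphi_0(\infty)=\infty.$$
This is a holomorphic realization of $U=\{t(s)>0\}$ with $h=|dz|^2/t(s)^2$. Here $U$ is a union of strips, and $h$ is the complete hyperbolic metric on each.

Let $\kappa$ be the Cantor function, extended by constants. The homeomorphism $x\mapsto x+\kappa(x)$ is a translation on every component of the complement of the Cantor set. Applying it to the $x$-coordinate gives a second holomorphic realization $(C_1,\varphi_1)$ of the same datum.

An isometry from $C_0$ to $C_1$ would fix $\infty$, the only point common to the closures of all the strips of $S\setminus\Lambda$. It would therefore be a similarity. Its ratio would be 1, because the widest strip has width $1/3$ in both sets. But the strips span a band of width 1 for $C_0$ and of width 2 for $C_1$. ∎

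**Proof of Corollary 3.** Weld two discs conformally along the given quasisymmetric map. This gives $\hat{\mathbb C}$ with a quasicircle $E$. Let $h$ be the complete conformal metric of curvature $K$ on its complement. Every quasicircle with this gluing map yields a holomorphic realization of that datum.

Quasicircles have zero area. They are removable for continuous $W^{1,2}$ functions, because circles are and $W^{1,2}$ is quasiconformally invariant. Apply Theorem 1(b). ∎

**Proof of Corollary 4.** (a) Write the structures as $C_i/\Gamma_i$, with compatible orientations. The identity of $M$ lifts to an equivariant homeomorphism $f:C_1\to C_2$. It is a quasi-isometry, so it extends to a homeomorphism of the closures.

By Marden's isomorphism theorem [Ma], $f|_{\Lambda_1}$ is the restriction of a quasiconformal map of $S$. By Ahlfors' theorem, $\Lambda_1$ has zero area. Quasiconformal maps lie in $W^{1,p}$ for some $p>2$, so Morrey's inequality shows that the graph of $f|_{\Lambda_1}$ is $\mathcal H^2$-null.

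Apply Theorem 2 with any orientation-preserving $\varphi_1$, with $\varphi_2=f\varphi_1$, and with $N=E$. We obtain an element of $G$ that maps $C_1$ to $C_2$ and agrees with $f$ on $\Sigma_1$. It is equivariant, since an element of $G$ is determined by its restriction to $\Sigma_1$. The geodesic homotopy between it and $f$ is equivariant and constant on the boundary.

(b) By Ahlfors–Bers theory, we can write $M=(\mathbb H^3\cup\Omega)/\Gamma$, where $\Gamma$ is convex cocompact and $\Omega/\Gamma$ has the conformal structure of $d$. Lift $d$ to a metric $h$ on $\Omega$, and let $(C,\varphi)$ be the conformal realization of $(\Omega,h)$.

For $\alpha\in\Gamma$, the pair $(C,\varphi\alpha)$ is another conformal realization. So $\varphi\alpha=j(\alpha)\varphi$ for a unique $j(\alpha)\in G$. The homomorphism $j$ is faithful and discrete, because its action on $\hat\Sigma$ is conjugate to that of $\Gamma$ on $\hat{\mathbb C}$. Moreover $\Sigma/j(\Gamma)=(\partial M,d)$.

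Suppose $\dim C=3$, and put $M'=C/j(\Gamma)$. Since $C$ is contractible, $\varphi|_\Omega$ extends equivariantly over $\mathbb H^3\cup\Omega$. This gives a homotopy equivalence $M\to M'$ that restricts to a homeomorphism of the boundaries. So $\partial M'$ is null-homologous mod 2, which forces $M'$ to be compact. Both manifolds are orientable and irreducible. By Waldhausen's theorem [He, Theorem 13.6], such a homotopy equivalence is homotopic, relative to the boundary, to a homeomorphism. ∎
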